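\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Delaunay ends and splitting of positive solutions to the logarithmic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study positive solutions of $\Delta u+u\log u^2=0$ in $\R^n$, $n\ge2$, without assuming finite energy, boundedness or symmetry. We prove the analogue of the Korevaar--Kusner--Solomon theorem on constant mean curvature surfaces. If $u$ decays outside finitely many directions, then along each of them it converges exponentially to a Gausson times a periodic function of one variable. The forces and torques of these ends balance, and a solution with two ends is exactly periodic. We also prove a half-space theorem for $n\le3$ and a splitting theorem in all dimensions. The main tool is a positive semidefinite, divergence-free stress tensor. We construct such a tensor for the cubic Schr\"odinger equation too, and for every integer power, and obtain a monotonicity formula for all bounded positive solutions.
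\end{abstract}

\section{Introduction}

We are concerned with the classical solutions of
\begin{equation}\label{eq}
\Delta u+u\log u^2=0,\qquad u>0\quad\text{in }\R^n,\qquad n\ge2 .
\end{equation}
The basic example is the Gausson $G_n(x)=e^{(n-|x|^2)/2}$ of \cite{BM}; we give the same name to its translates. It is the only positive solution of finite energy \cite{AMS,Troy}. The radial sign-changing states are now classified as well. Tang \cite{Tang} proved the uniqueness conjecture of Berestycki and Lions \cite{BL} for
\begin{equation}\label{pow}
\Delta u-u+|u|^{p-1}u=0
\end{equation}
when $n\ge3$, and Liu, Sun and Zou \cite{LSZ} proved it for the logarithmic equation. See \cite{ZZ,YZ} for later developments.

Much less is known about solutions that decay only in some directions. Dancer \cite{Dancer} found positive solutions of \eqref{pow} that are periodic in one variable and decay in the others. They resemble the Delaunay surfaces of constant mean curvature. This analogy led to the construction of solutions with several ends by Malchiodi \cite{Mal}, del Pino, Kowalczyk, Pacard and Wei \cite{DKPW}, and Santra and Wei \cite{SW}.

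For surfaces there is also a classification. By Meeks \cite{Meeks} and Korevaar, Kusner and Solomon \cite{KKS}, a properly embedded surface of finite topology and nonzero constant mean curvature cannot have one end. If it has two ends it is a Delaunay surface, and in general each end is exponentially asymptotic to one. This raises the following question.

\medskip
\noindent\textbf{The classification problem.} \emph{Is every end of a positive solution asymptotically periodic? Is every solution with two ends periodic?}
\medskip

Axial symmetry has been proved under additional hypotheses in \cite{BF,GMX,FMR}. Periodicity is a different matter, since the axially symmetric problem is still a partial differential equation. For some nonlinearities it is false: Pol\'a\v cik and Valdebenito \cite{PV} constructed quasiperiodic solutions. We answer both questions affirmatively for \eqref{eq}, in every dimension.

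The positive solutions on $\R$ of $w''+w\log w^2=0$ are described by their energy
\[
E(w)=\tfrac12w'^2+F(w)\in[-\tfrac12,0],\qquad F(w)=\tfrac12w^2(\log w^2-1).
\]
If $E=0$, then $w$ is a Gausson. If $E<0$, then $w$ is periodic and $\max w<e^{1/2}$; this includes $w\equiv1$. A \emph{Delaunay solution} of \eqref{eq} is a function
\[
U_{e,a,w}(x)=G_{n-1}\big(x-(x\cdot e)e-a\big)\,w(x\cdot e),\qquad |e|=1,\quad a\perp e,\quad E(w)<0 .
\]
For any solution $u$ we put
\[
\Sigma=\{u\ge1\},\qquad d(x)=\dist(x,\Sigma),\qquad
\Gamma=\Big\{\lim \frac{x_i}{|x_i|}:\ x_i\in\Sigma,\ |x_i|\to\infty\Big\}.
\]
By Lemma \ref{tail}, a unit vector lies outside $\Gamma$ exactly when $u\to0$ at infinity in some cone around it. Our main result is the following.

\begin{theorem}\label{main}
Let $u$ be a solution of \eqref{eq} that is not a Gausson. The following are equivalent.
\begin{itemize}
\item[(a)] The set $\Gamma$ is finite.
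\item[(b)] $\sup u<e^{n/2}$, and $\int_{B_R}u^2=O(R)$ as $R\to\infty$.
\item[(c)] There are $k\ge2$ Delaunay solutions $U_j=U_{e_j,a_j,w_j}$ with distinct directions $e_j$, and constants $C,\gamma>0$, such that
\[
\Big|u(x)-\sum_{j:\ x\cdot e_j>0}U_j(x)\Big|\le Ce^{-\gamma|x|}\qquad\text{in }\R^n .
\]
\end{itemize}
In this case
\begin{equation}\label{bal}
\sum_jE(w_j)\,e_j=0,\qquad \sum_jE(w_j)\,a_j\wedge e_j=0 .
\end{equation}
Moreover, $u$ is the product of a solution on $\operatorname{span}\{e_1,\dots,e_k\}$, which has dimension at most $k-1$, and a Gausson in the remaining variables.
\end{theorem}

The next theorem gives further conditions under which a Gausson splits off exactly.

\begin{theorem}\label{split}
Let $u$ be a solution of \eqref{eq}.
\begin{itemize}
\item[(i)] If $\Gamma\subset\{e,-e\}$, then $u$ is a Gausson or a Delaunay solution.
\item[(ii)] If $\liminf_{R\to\infty}R^{-1}\int_{B_R}u^2=0$, then $u$ is a Gausson.
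\item[(iii)] If $n\le3$ and $u<1$ on a half-space $\{x_1>b\}$, then $u=G_1(x_1-a)\,w(x_2,\dots,x_n)$.
\item[(iv)] Write $x=(z,y)\in\R^{n-l}\times\R^l$ with $1\le l<n$, and suppose that $u<1$ for $|z|\ge R_0$. If $l\le2$, or if $\inf_yu(0,y)>0$, then $u=G_{n-l}(z-a)\,w(y)$.
\end{itemize}
In (iii) and (iv), $w$ solves the same equation in fewer variables.
\end{theorem}

Part (iii) is a counterpart of the half-space theorem of Hoffman and Meeks \cite{HM}. Both theorems rest on the tensor
\begin{equation}\label{T}
T=u^2\,(I+D^2\log u).
\end{equation}
It is divergence free, and it is positive semidefinite for every solution of \eqref{eq}. The usual stress tensor of a focusing equation has no sign, so $T$ takes over the role that Modica's inequality \cite{Modica} plays for the Allen--Cahn equation. A nonlocal substitute for \eqref{T} exists for the cubic equation, and in fact for every integer power.

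\begin{theorem}\label{cubic}
Let $p\ge2$ be an integer and $u$ a bounded positive solution of \eqref{pow} in $\R^n$. There is a smooth symmetric matrix field $T$ with
\[
T\ge0,\qquad \dv T=0,\qquad \tr T\le Ce^{-d/4},
\]
such that $T(e,e)\equiv0$ only if $u$ is even about a hyperplane orthogonal to $e$ and strictly decreasing away from it. The quantity $R^{-1}\int_{B_R(x)}\tr T$ is nondecreasing in $R$. Furthermore:
\begin{itemize}
\item[(i)] If $\liminf_{R\to\infty}R^{-1}\int_{B_R}u^2=0$, then $u$ is radial about some point and tends to zero.
\item[(ii)] If $n\le3$ and $u<1$ on a half-space, then $u$ is even about a parallel hyperplane and strictly decreasing away from it.
\end{itemize}
\end{theorem}

We do not prove periodicity for \eqref{pow}, and we do not construct solutions of \eqref{eq} with three or more ends.

Several ingredients come from earlier work. The inequality $D^2\log u\ge-I$ is a matrix Harnack estimate of Hamilton's type \cite{Ham}; for scalar estimates of this kind for the logarithmic equation see \cite{Yang,CFL}. We include a proof because we need it with no growth assumption. The passage from monotonicity to finitely many ends is modelled on stationary networks \cite{AA} and on Wang's theorem for the Allen--Cahn equation \cite{Wang}. Theorem \ref{cubic} combines a fixed point of the kind used for Markov fields on trees \cite{Zach} with the stress of Irving and Kirkwood \cite{IK}.

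The main difficulty in Theorem \ref{main} is that an isolated bump carries almost no stress, so integral identities for $T$ do not see it. We use instead that the components of $x+\nabla\log u$ are harmonic for the weight $u^2$. This excludes both ends with zero force and stray bumps beside a genuine end.

Section 2 contains the universal estimates. The three theorems are proved in Section 3.

\section{Preliminaries}

Until Subsection \ref{secpow}, $u$ is a solution of \eqref{eq}. Positive constants $C,\kappa,\gamma$ may change from line to line. We write
\[
v=\log u,\qquad \varphi=v+\tfrac12|x|^2,\qquad c=\nabla\varphi,\qquad S=D^2\varphi,\qquad L=\Delta+2\nabla v\cdot\nabla=u^{-2}\dv(u^2\nabla\,\cdot\,).
\]
Then $\Delta v+|\nabla v|^2+2v=0$. Differentiating this equation gives
\begin{equation}\label{ids}
Lc=0,\qquad LS=2S-2S^2,\qquad \tr S=n-2v-|\nabla v|^2 .
\end{equation}
The first identity says that $T=u^2S$ is divergence free.

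\subsection{Some basic properties}

The function $s\log s^2$ is decreasing on $(0,1/e]$. Hence the comparison principle holds for sub- and supersolutions in this range.

\begin{lemma}\label{harnack}
We have $S\ge0$. In particular $|\nabla v|^2\le n-2v$ and $u\le e^{n/2}$.
\end{lemma}

\begin{proof}
Choose $A\ge n$ with $e^{-A}\le\min_{\overline B_1}u$. Then $e^{-A|x|^2}$ is a subsolution for $|x|\ge1$, is at most $1/e$ there, and tends to zero. By comparison, $v\ge-A(1+|x|^2)$.

Let $Q=-\tr S$. By \eqref{ids}, $LQ\ge2Q^2/n$ wherever $Q\ge0$. For a cutoff $\eta\ge0$, at a positive maximum of $\eta Q$ we get
\begin{equation}\label{bern}
\tfrac2n\,\eta Q\le|L\eta|+2|\nabla\eta|^2/\eta .
\end{equation}
Take $\eta=\zeta(x/R)^2$, where $R\ge1$ and $\zeta$ is a fixed cutoff equal to $1$ on $B_1$. On its support $|\nabla v|^2\le Q+CR^2$, so \eqref{bern} gives $\eta Q\le C+C\sqrt{\eta Q}$. Thus $Q$ is bounded above, and $|\nabla v|\le C(1+|x|)$.

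Now let $Q=-S(e,e)$ with $|e|=1$. Again $LQ\ge2Q^2$ wherever $Q\ge0$, so \eqref{bern} holds. Take $\eta=(1-\varepsilon\log(2+|x|^2))_+^2$. By the gradient bound, the right side of \eqref{bern} is $O(\varepsilon)$. Letting $\varepsilon\to0$ gives $Q\le0$.
\end{proof}

\begin{lemma}\label{rigid}
If $S(e,e)$ vanishes at one point, $|e|=1$, then $u$ is the product of $G_1(x\cdot e-a)$ and a solution on $e^\perp$. If $S$ vanishes at one point, then $u$ is a Gausson.
\end{lemma}

\begin{proof}
By \eqref{ids}, $(L-2)S(e,e)\le0$. The strong maximum principle gives $S(e,e)\equiv0$, and then $Se\equiv0$ since $S\ge0$. So $c\cdot e$ is a constant $a$, that is, $\partial_ev=a-x\cdot e$. Both claims follow.
\end{proof}

\subsection{The decay rate away from $\Sigma$}

Put $\rho=\sqrt{n-2v}$, so that $u^2=e^{n-\rho^2}$. By Lemma \ref{harnack}, $\rho$ is $1$-Lipschitz. So if $\inf_iu(x_i)>0$, a subsequence of $u(\cdot+x_i)$ converges smoothly on compact sets to a solution of \eqref{eq}.

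\begin{lemma}\label{tail}
The set $\Sigma$ is nonempty, and $d-C\le\rho\le d+\sqrt n$. Consequently
\begin{equation}\label{dec}
|\nabla v|\le d+\sqrt n,\qquad u+|\nabla u|+\tr T\le Ce^{-d^2/4}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $u<1$ on $\overline B_R$ with $R\ge n+2$. The function $\theta=(1-|x|^2/R^2)^2$ satisfies $\Delta\theta+\theta\ge0$ and $|\nabla\theta|^2\le16\theta/R^2$ in $B_R$. Let $t>0$ be the largest number with $-v\ge t\theta$. At an interior contact point the equation gives $t|\nabla\theta|^2\ge\Delta\theta+2\theta\ge\theta$. Hence $t\ge R^2/16$. This shows that $\Sigma\ne\emptyset$, and that $u\le e^{-d^2/16}$ wherever $d>n+2$.

Let $b=1+n^2/8$. If $d(0)$ is large, then $u\le e^{-b}$ on $B_R$ with $R=d(0)-C$. Put $r=\sqrt{1+|x|^2}$ and $\omega=b+\frac12(R-r)^2$. For $r\le R$,
\[
\Delta\omega-|\nabla\omega|^2+2\omega\ge\Big(\frac{R-r}r\Big)^2-n\frac{R-r}r+2b\ge0 .
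\]
So $e^{-\omega}$ is a supersolution, and comparison gives $\rho(0)\ge R-1$. By translation, $\rho\ge d-C$. The upper bound holds because $\rho\le\sqrt n$ on $\Sigma$. Finally, \eqref{dec} follows from $|\nabla v|\le\rho$ and $\tr S\le\rho^2$.
\end{proof}

\subsection{Stress tensors and weighted inequalities}

\begin{lemma}\label{stress}
Let $T\ge0$ be any smooth, symmetric, divergence-free matrix field on $\R^n$. Put $\hat x=x/|x|$ and $\tau=\tr T-T(\hat x,\hat x)\ge0$.
\begin{itemize}
\item[(i)] For $0<r<R$,
\[
\frac1R\int_{B_R}\tr T-\frac1r\int_{B_r}\tr T=\int_{B_R\setminus B_r}\frac{\tau}{|x|}.
\]
\item[(ii)] If $\int_{B_R}(x\cdot e-b)_+^2\tr T=O(R^2)$, then $T(e,e)=0$ on $\{x\cdot e>b\}$.
\item[(iii)] Write $x=(z,y)\in\R^{n-1}\times\R$. Let $\psi$ be smooth, with compact support in $z$ locally uniformly in $y$. Then $I(y)=\int T_{nn}\psi\,dz$ satisfies
\[
I'=\int\sum_iT_{ni}\,\partial_i\psi\,dz,\qquad I''=\int T:D^2\psi\,dz .
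\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $\int_{B_r}\tr T=r\int_{\partial B_r}T(\hat x,\hat x)$, and (iii) from integration by parts in $z$. For (ii), test $\dv T=0$ with $(x\cdot e-b)_+\eta^2e$. The Cauchy--Schwarz inequality for $T$ gives
\[
\int_{\{x\cdot e>b\}}\eta^2\,T(e,e)\le4\int(x\cdot e-b)_+^2\,|\nabla\eta|^2\tr T .
\]
For the logarithmic cutoff between $B_R$ and $B_{R^2}$, the right side is $O(1/\log R)$.
\end{proof}

We need two more inequalities. If $Lg=0$, or if $g\ge0$ and $Lg\ge0$ weakly, then for Lipschitz cutoffs $\eta$,
\begin{equation}\label{cacc}
\int u^2|\nabla(g\eta)|^2\le\int u^2g^2|\nabla\eta|^2 .
\end{equation}
Next, let $z$ be a group of variables, and suppose $|\nabla_z\varphi|\le C$ on the support of a bounded Lipschitz function $\psi$. There $\dv_z(u^2z)\le C\mathbf 1_{\{|z|\le A\}}-(1+|z|^2)u^2$ for some $A$. Multiplying by $\psi^2$ and integrating by parts gives
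\begin{equation}\label{hardy}
\int u^2\psi^2\,dz\le C\int_{|z|\le A}\psi^2\,dz+\int u^2|\nabla_z\psi|^2\,dz .
\end{equation}

\section{Proof of the main results}

\subsection{The analysis of partially localized solutions}

\begin{proof}[\bf Proof of Theorem \ref{split}]
(i) Let $e$ point along the $y$-axis. For each $\varepsilon>0$ we have $\Sigma\subset\{|z|\le\varepsilon|y|+C_\varepsilon\}$. By \eqref{dec}, Lemma \ref{stress}(iii) therefore extends to $\psi=1$ and $\psi=\sqrt{1+|z|^2}$. The first choice shows that $\int T_{nn}\,dz$ is constant. For the second, $I$ is then $o(|y|)$ as $y\to\pm\infty$. It is also convex, hence constant. So $T:D^2\psi\equiv0$, and $T$ vanishes in all the $z$-directions. Now apply Lemma \ref{rigid}.

(ii) Since $\tr T=nu^2+\frac12\Delta(u^2)-2|\nabla u|^2$, a cutoff gives
\begin{equation}\label{mass}
\int_{B_R}\tr T\le C\int_{B_{2R}}u^2\qquad(R\ge1).
\end{equation}
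Lemma \ref{stress}(i) then forces $T\equiv0$.

Part (iii), and part (iv) with $l\le2$, follow from \eqref{dec}, Lemma \ref{stress}(ii) and Lemma \ref{rigid}.

It remains to prove (iv) when $\inf_yu(0,y)>0$. We adapt De Giorgi's iteration. Here $|\rho-|z||\le C$, so $\varphi=\frac12|y|^2+O(1+|z|)$. By convexity $|\nabla_z\varphi|\le C$. We must show that each component $h$ of $\nabla_z\varphi$ is constant. If not, normalize it so that $\sup h=1$ and $\inf h=-1$.

Let $\mathcal S=\{|z|\le A\}$ and $\mathcal S_r=\mathcal S\cap\{|y|\le r\}$. On $\mathcal S$ the function $u$ is bounded below. Apply \eqref{cacc} and \eqref{hardy} with $g=(h-t)_+$, $\eta=e^{-(|y|-r)_+/\ell}$ and $\psi=g\eta$. For $\ell\ge2$ we obtain
\begin{equation}\label{dg}
\int_{\{|y|\le r\}}u^2|\nabla g|^2\le\frac C{\ell^2}\int_{\mathcal S}g^2e^{-2(|y|-r)_+/\ell}.
\end{equation}

Changing the sign of $h$ if necessary, we may assume that $h\le0$ on at least half of $\mathcal S_{2R}$ for a sequence $R\to\infty$. Let $m_i=R^{-l}|\{h>1-2^{-i}\}\cap\mathcal S_{2R}|$. The $L^1$ Poincar\'e inequality on $\mathcal S_{2R}$ and \eqref{dg} with $\ell=R$ give $m_{i+1}^2\le C(m_i-m_{i+1})$. Hence $m_i\le C/\sqrt i$. So for any $\varepsilon>0$ there is $\delta>0$, independent of $R$, with $|\{h>1-2\delta\}\cap\mathcal S_{2R}|\le\varepsilon R^l$.

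Set
\[
t_j=1-\delta-2^{-j}\delta,\qquad r_j=(1+2^{-j})R,\qquad V_j=|\{h>t_j\}\cap\mathcal S_{r_j}|,\qquad \alpha_j=\varepsilon16^{-lj}.
\]
Suppose $V_j\le\alpha_jR^l$ and $\alpha_jR^l\ge1$. Use \eqref{dg} with $t=t_j$, $r=(r_j+r_{j+1})/2$ and $\ell=2^{-j-2}R/\log(1/\alpha_j)$. Since $16^j\le R$, we have $\ell\ge2$ for large $R$. The right side of \eqref{dg} is at most $C\delta^2\ell^{-2}\alpha_jR^l$.

Any $\psi\in H^1(\mathcal S)$ that vanishes outside a set of measure $V$ satisfies $\int\psi^2\le C(1+V)^{2/l}\int|\nabla\psi|^2$. This is Poincar\'e's inequality on boxes of side $C(1+V)^{1/l}$. Apply it to $g$, cut off between $r_{j+1}$ and $r$. If $\varepsilon$ is small, we get
\[
V_{j+1}\le C16^j\alpha_j^{1+2/l}\log^2(1/\alpha_j)\,R^l\le C\varepsilon^{1/l}\alpha_jR^l\le\alpha_{j+1}R^l .
\]
We iterate until $\alpha_jR^l<1$ and then let $R\to\infty$. This yields $|\{h>1-\delta\}\cap\mathcal S|\le1$. Now \eqref{dg} with $r=\ell\to\infty$ shows that $(h-1+\delta)_+$ is constant, hence zero. This contradicts $\sup h=1$.
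\end{proof}

\subsection{The analysis of the ends}

In this subsection $\Gamma=\{e_1,\dots,e_k\}$ is finite. When we study one direction, we use coordinates $(z,y)\in\R^{n-1}\times\R$ in which it is the positive $y$-axis, and $y$ is large. Fix $\delta\le1/10$ so that each cone $\{|z|\le4\delta y\}$ contains no other direction of $\Gamma$. For every $\varepsilon\in(0,\delta)$,
\begin{equation}\label{cone}
d\ge\varepsilon y/2\qquad\text{on }\{\varepsilon y\le|z|\le\delta y,\ y\ge y_\varepsilon\}.
\end{equation}
Let $\chi=\chi_0(z/y)$ be a smooth cutoff, equal to $1$ for $|z|\le\delta y/4$ and to $0$ for $|z|\ge\delta y/2$.

\begin{lemma}\label{flux}
Each direction has a \emph{force} $\Phi\ge0$ such that $\int\chi T_{nn}\,dz=\Phi+O(e^{-\kappa y^2})$. If $\Phi>0$, then for large $y$,
\begin{equation}\label{low}
d(0,y)\le C,\qquad S_{nn}(z,y)\ge\kappa e^{-2|z|^2}.
\end{equation}
\end{lemma}

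\begin{proof}
Let $I_g=\int\chi T_{nn}\,g(z)\,dz$. By Lemma \ref{stress}(iii), \eqref{dec} and \eqref{cone}, we have $I_1'=O(e^{-\kappa y^2})$. This proves the first claim. For $g=\sqrt{1+|z|^2}$ and $g=|z|^2$ the same facts give
\[
I_g''\ge-Ce^{-\kappa y^2}.
\]
If in addition $I_g=o(y)$, then $I_g'\to0$. Hence $I_g'\le Ce^{-\kappa y^2}$ and $I_g$ is bounded. By \eqref{cone}, the boundedness of $I_1$ gives $I_g=o(y)$ for the first $g$. The boundedness of that $I_g$ in turn gives $I_g=o(y)$ for the second. Thus $\int\chi|z|^2T_{nn}\,dz\le C$.

Let $\Phi>0$. Then $\int_{|z|\le A}T_{nn}\,dz\ge\Phi/2$ for some $A$, and \eqref{dec} gives $d(0,y)\le C$. Put $r=|x-(0,y)|$, so that $|\nabla v|\le r+C$. Then
\[
(L-2)e^{-2r^2}\ge(8r^2-Cr-C)e^{-2r^2}\ge0\qquad\text{for }r\ge r_0 .
\]
On $\{r\le r_0\}$ we have $S_{nn}\ge\kappa$ uniformly in $y$. Otherwise a limit of translates would have $S_{nn}\equiv0$ by Lemma \ref{rigid}, against the lower bound $\Phi/2$. Since $(L-2)S_{nn}\le0$, the maximum principle on $\{r\ge r_0\}$ completes the proof.
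\end{proof}

We now look at $u$ from far away. Given $R_i\to\infty$, pass to a subsequence along which $\Sigma/R_i$ converges locally in the Hausdorff sense to a closed set $K$. Then $0\in K\subset\bigcup_j[0,\infty)e_j$. By \eqref{low}, $K$ contains every ray of positive force. Let $d_K=\dist(\cdot,K)$. Lemma \ref{tail} gives, locally uniformly,
\begin{equation}\label{blow}
\frac{\log u^2(R_ix)}{R_i^2}\to-d_K^2(x),\qquad
\frac{\varphi(R_ix)}{R_i^2}\to\varphi_\infty(x)=\frac{|x|^2-d_K^2(x)}2=\sup_{q\in K}\Big(q\cdot x-\frac{|q|^2}2\Big).
\end{equation}
The functions in the second limit are convex, so their gradients $c^i(x)=c(R_ix)/R_i$ are locally bounded. Moreover,
\begin{equation}\label{near}
\text{if }x_i\to x,\text{ every limit of }c^i(x_i)\text{ lies in the convex hull of the points of }K\text{ nearest to }x,
\end{equation}
because this convex hull is the subdifferential of $\varphi_\infty$ at $x$.

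\begin{lemma}\label{force}
Every direction of $\Gamma$ has positive force.
\end{lemma}

\begin{proof}
Suppose $e_j$ has zero force. Choose $R_i$ so that $e_j\in K$. Let $K_0\ne\emptyset$ be the part of $K\setminus\{0\}$ lying on rays of zero force.

\emph{Step 1. There is $\varepsilon>0$ such that $K\cap B_{\varepsilon|q|}(q)=\{q\}$ for all $q\in K_0$.}
Use coordinates adapted to the ray of $q$. For small $\varepsilon$, the integral of $T_{nn}$ over $B_{\varepsilon R_i|q|}(R_iq)$ is $O(e^{-\kappa R_i^2|q|^2})$, with $\kappa$ independent of $\varepsilon$ and $q$. On this ball $\log u^2\ge-(\varepsilon^2|q|^2+o(1))R_i^2$. If $\varepsilon^2<\kappa$, it follows that $\partial_y^2\varphi_\infty=0$ in $B_{\varepsilon|q|}(q)$. Now $\varphi_\infty\le|x|^2/2$, with equality exactly on $K$. An affine function on a segment of the ray can touch this parabola from below only once.

\emph{Step 2. Let $q\in K_0$ and $2r=\dist(q,K\setminus\{q\})$. Then some $q'\in K$ with $|q'-q|=2r$ satisfies $(q'-q)\cdot q\ge0$.}
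Suppose not. By compactness there is $\eta\in(0,r)$ such that $(q'-q)\cdot q\le-2\eta$ for all $q'\in K\setminus\{q\}$ with $|q'-q|\le2r+6\eta$. Put
\[
g_i=\big((c^i-q)\cdot q+\eta\big)_+ .
\]
These are locally bounded subsolutions for the weight $u^2(R_i\,\cdot)$. Consider the shell $r+3\eta\le|x-q|\le r+4\eta$. By \eqref{near}, for large $i$ the function $g_i$ vanishes on the part of the shell where $d_K\le r+2\eta$. On the other hand, $d_K\le r+\eta$ in $B_{r+\eta}(q)$. So \eqref{cacc}, with a cutoff across the shell, and \eqref{blow} give
\[
\int_{B_{r+\eta}(q)}|\nabla g_i|^2\le\exp\Big(R_i^2\big[(r+\eta)^2-(r+2\eta)^2+o(1)\big]\Big)\to0 .
\]
By \eqref{near}, $g_i\to\eta$ near $q$. Also $g_i\to0$ on the open set $\{d_K(x)<r<|x-q|<r+\eta\}$, which is nonempty. This contradicts Poincar\'e's inequality.

\emph{Step 3.} By Steps 1 and 2, $|q'|^2\ge|q|^2+4r^2\ge(1+\varepsilon^2)|q|^2$. If $q'$ lay on a ray contained in $K$, it would be the projection of $q$ on that ray, and then $|q'|\le|q|$. Hence $q'\in K_0$, and $\dist(q',K\setminus\{q'\})\le2r$. Repeating the argument gives points of $K_0$ tending to infinity, each within $2r$ of another point of $K$. This contradicts Step 1.
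\end{proof}

\begin{lemma}\label{cyl}
For each direction, $|\nabla_z\varphi|\le C$ on $\{|z|\le\delta y/2\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{force}, $K$ is always the full union of the rays. So \eqref{near} gives
\[
c=(0,y)+o(y),\qquad \nabla v=(-z,0)+o(y)\qquad\text{uniformly on }\{|z|\le\delta y\}.
\]
Let $\Lambda=y^2\exp\big(\frac12(|z|^2-\delta^2y^2)\big)$. On this cone
\[
L\Lambda=\big(\delta^4y^2-|z|^2+o(y^2)\big)\Lambda,\qquad L(1/c_n)=2|\nabla c_n|^2/c_n^3\ge2S_{nn}^2/c_n^3 .
\]
For $|z|\ge2\delta^2y$ we have $L\Lambda<0$. For $|z|\le2\delta^2y$, \eqref{low} and $\delta\le1/10$ give
\[
L\Lambda\le Cy^4e^{-0.48\,\delta^2y^2},\qquad L(1/c_n)\ge\kappa y^{-3}e^{-0.16\,\delta^2y^2}.
\]
Hence $L(1/c_n-\Lambda)>0$ on $\{|z|\le\delta y,\ y\ge y_0\}$ for some $y_0$.

Let $\theta$ be a unit vector orthogonal to the axis, and let $\varepsilon>0$. The function
\[
H=c\cdot\theta-\varepsilon c_n+1/c_n-\Lambda
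\]
has no interior maximum in this region. It tends to $-\infty$ as $y\to\infty$. It is negative on the lateral boundary, where $\Lambda=y^2$. On $\{y=y_0\}$ it is bounded above independently of $\varepsilon$. Letting $\varepsilon\to0$ gives $c\cdot\theta\le C+\Lambda$, and $\Lambda$ is bounded for $|z|\le\delta y/2$.
\end{proof}

\begin{proposition}\label{end}
For each $e\in\Gamma$ there is a Delaunay solution $U=U_{e,a,w}$ such that $|u-U|\le Ce^{-\gamma y}$ on $\{|z|\le\delta y/2\}$.
\end{proposition}

\begin{proof}
By \eqref{low} and Lemma \ref{cyl}, on this cone
\begin{equation}\label{gauss}
v=-\tfrac12|z|^2+O(1+|z|).
\end{equation}
Let $h$ be a component of $\nabla_z\varphi$, and put $D(t)=\int_{\{y>t\}}\chi^2u^2|\nabla h|^2$. Let $\bar h$ be the mean of $h$ over $\{|z|\le A\}\times(t,t+1)$. Apply \eqref{cacc} to $h-\bar h$, with $\eta$ equal to $\chi$ times a cutoff in $y$ that rises on $(t,t+1)$ and falls on $(R,2R)$. Since $h$ is bounded, the falling part contributes $O(1/R)$. Thus $D$ is finite, and
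\[
D(t+1)\le C\int_{\{t<y<t+1\}}\chi^2u^2(h-\bar h)^2+Ce^{-t}\le C\big(D(t)-D(t+1)\big)+Ce^{-t}.
\]
The last step uses \eqref{hardy} and Poincar\'e's inequality. It follows that $D(t)\le Ce^{-\gamma t}$.

Consider the region $|z|\le\varepsilon\sqrt y$ with $\varepsilon$ small. Near it, $u^2\ge\kappa e^{-2\varepsilon^2y}$ and $|\nabla v|\le C\sqrt y$. Interior estimates for $Lh=0$ on balls of radius $y^{-1/2}$ give $|\nabla h|\le Ce^{-\gamma y}$ there, with a smaller $\gamma$. Hence, for some $a\in\R^{n-1}$, in this region
\begin{equation}\label{trans}
\nabla_zv=-(z-a)+O(e^{-\gamma y}),\qquad \Delta_zv=-(n-1)+O(e^{-\gamma y}).
\end{equation}
Therefore $\tilde w(y)=e^{-(n-1)/2}u(a,y)$ satisfies
\[
\tilde w''+\tilde w\log\tilde w^2=O(e^{-\gamma y}).
\]
It lies between positive constants and has bounded derivative. So its energy converges exponentially to a limit $E$. The limits of its translates are solutions on $\R$ bounded away from zero, whence $E<0$.

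If $E=-\frac12$, then $\tilde w\to1$ exponentially. Otherwise, use the energy and an angle $\vartheta$ as coordinates near the closed orbit of energy $E$. With $\Omega$ the frequency of that orbit, $\vartheta'=\Omega+O(e^{-\gamma y})$. In both cases $\tilde w-w$ decays exponentially for some periodic solution $w$.

Integrating \eqref{trans} in $z$ proves the claim for $|z|\le\varepsilon\sqrt y$. In the rest of the cone, both $u$ and $U$ are exponentially small by \eqref{gauss}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{(a) implies (c).} By Theorem \ref{split}(i), $k\ge2$. Outside the cones of Proposition \ref{end} we have $d\ge\kappa|x|$ for large $|x|$. So (c) follows from that proposition and \eqref{dec}.

\emph{(c) implies (b).} The growth bound is clear, and $\limsup_{|x|\to\infty}u<e^{n/2}$. If $u=e^{n/2}$ at some point, then $S=0$ there by \eqref{ids}, and $u$ is a Gausson.

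\emph{(b) implies (a).} There is $\kappa_0>0$ such that $\int_{B_1(x)}\tr T\ge\kappa_0$ for all $x\in\Sigma$. Otherwise, by Lemma \ref{rigid}, translates of $u$ would converge to a Gausson, against $\sup u<e^{n/2}$. By monotonicity,
\begin{equation}\label{dens}
\int_{B_r(x)}\tr T\ge\kappa_0r\qquad(x\in\Sigma,\ r\ge1).
\end{equation}
By \eqref{mass} and Lemma \ref{stress}(i), $\int\tau/|x|<\infty$. In particular $R^{-1}\int_{B_R}\tau\to0$.

For $\zeta\in C^\infty(\mathbb S^{n-1})$ put $X=\nabla(|x|\zeta(\hat x))$. The symmetric matrix $DX$ annihilates $\hat x$, so $|T:DX|\le C\tau/|x|$. Hence $\int_{\partial B_R}T(\hat x,X)$ has a limit $\sigma(\zeta)$ as $R\to\infty$. Since $|T(\hat x,X)-\zeta\tr T|\le C\sqrt{\tau\tr T}$, we obtain
\[
\frac1R\int_{B_R}\zeta(\hat x)\tr T\to\sigma(\zeta).
\]
Thus $\sigma$ is a finite positive measure on the sphere.

Let $e\in\Gamma$, and let $\zeta\ge0$ equal $1$ near $e$. Take $x_i\in\Sigma$ tending to infinity in the direction $e$, and use \eqref{dens} with $r=\varepsilon|x_i|$ for small $\varepsilon$. Comparing with the annulus $\big||x|-|x_i|\big|<\varepsilon|x_i|$ gives $2\varepsilon\sigma(\zeta)\ge\kappa_0\varepsilon$. So $\sigma(\{e\})\ge\kappa_0/2$, and $\Gamma$ is finite.

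\emph{The remaining claims.} The symmetric tensor $P=(\frac12|\nabla u|^2-F(u))I-\nabla u\otimes\nabla u$ is divergence free. Let $Y$ be a Killing field of $\R^n$. The flux of $PY$ out of $B_{2R}\cap\bigcap_j\{x\cdot e_j<R\}$ is zero. By elliptic estimates, $\nabla u-\nabla U_j$ also decays exponentially along the $j$-th end. Using $\int|\nabla G_{n-1}|^2=\int G_{n-1}^2\log G_{n-1}^2$, we find that the $j$-th face contributes
\[
-\|G_{n-1}\|_{L^2}^2\,E(w_j)\,e_j\cdot Y(a_j)+o(1).
\]
The rest of the boundary contributes $o(1)$. This proves \eqref{bal}, so the $e_j$ are linearly dependent.

Finally, if $e$ is orthogonal to all the $e_j$, then $\int_{B_R}(x\cdot e)^2\tr T=O(R)$ by (c) and \eqref{dec}. Lemmas \ref{stress}(ii) and \ref{rigid} give the splitting. \qed

\subsection{Proof of Theorem \ref{cubic}}\label{secpow}

Now $u$ solves \eqref{pow}, and $M=\max\{1,\sup u\}$. Let $\gamma_s$ be the centred Gaussian density with covariance $sI$, and put $\lambda(dt)=\frac12e^{-t/2}dt$ on $(0,\infty)$. The equation reads $u=\int\gamma_t*u^p\,\lambda(dt)$.

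\emph{Step 1. We have $\Sigma\ne\emptyset$ and $u\le Ce^{-d/2}$.} Suppose $u<1$ on a closed ball whose first Dirichlet eigenvalue is $1/2$. There $-\Delta(1-u)\ge u(1-u)$. Touching $1-u$ from below by a multiple of the first eigenfunction shows that $u\le1/2$ at the centre. Thus $\Delta u\ge u/2$ on $\{d\ge C\}$. Comparison on balls with the radial solution of $\Delta\psi=\psi/2$ gives the claim.

\emph{Step 2. A self-consistent mixture of Gaussians.} Let $\mathcal K$ be the set of positive Radon measures $\nu(d\xi,ds)$ on $\R^n\times(0,\infty)$ such that, for all $x$ and all $\varepsilon>0$,
\[
\int\gamma_s(x-\xi)\,d\nu=u(x),\qquad \int e^{s/4}\gamma_s(x-\xi)\,d\nu\le4M^{p+1},\qquad \int_{\{s<\varepsilon\}}\gamma_s(x-\xi)\,d\nu\le\varepsilon M^p .
\]
It is convex and contains $u^p(\xi)\,d\xi\,\lambda(ds)$. The first condition bounds $\nu(B_1(x)\times[\varepsilon,1/\varepsilon])$ uniformly in $x$. The other two control large and small $s$. Hence $\mathcal K$ is vaguely compact.

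A product of Gaussians is a Gaussian:
\[
\prod_{i=1}^p\gamma_{s_i}(x-\xi_i)=Z_p\,\gamma_{\bar s}(x-\bar\xi),\qquad \frac1{\bar s}=\sum\frac1{s_i},\qquad \bar\xi=\bar s\sum\frac{\xi_i}{s_i},
\]
where $Z_p$ is the integral of the left side. Let $\mu$ be the image of $Z_p\nu^{\otimes p}$ under $(\bar\xi,\bar s)$. Then $\int\gamma_s(x-\xi)\,d\mu=u^p(x)$. Since $\bar s\le p^{-2}\sum s_i$, H\"older's inequality gives
\begin{equation}\label{mom}
\int e^{s/4}\gamma_s(x-\xi)\,d\mu\le(4M^{p+1})^{1/p}\,u(x)^{p-1/p}\le2M^pu(x).
\end{equation}
Let $\mathcal F\nu$ be the image of $\mu\otimes\lambda$ under $(\xi,s,t)\mapsto(\xi,s+t)$. By the equation, \eqref{mom} and $\int e^{t/4}d\lambda=2$, the map $\mathcal F$ sends $\mathcal K$ into itself.

It is also continuous. Indeed, vague convergence in $\mathcal K$ implies weak convergence of the measures $\gamma_s(x-\xi)\nu$, since their masses are fixed. For bounded continuous $g$, dominated convergence then applies to
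\[
\int g\,\gamma_s(\xi)\,d\mathcal F\nu=\iint\gamma_t(x)\Big[\int g(\bar\xi,\bar s+t)\prod_i\gamma_{s_i}(x-\xi_i)\,d\nu^{\otimes p}\Big]dx\,\lambda(dt).
\]
By the Schauder--Tychonoff theorem, we may fix $\nu$ with $\mathcal F\nu=\nu$.

\emph{Step 3. The tensor.} Define
\[
d\pi=\gamma_{s+t+s'}(\xi'-\xi)\,\mu(d\xi,ds)\,\mu(d\xi',ds')\,\lambda(dt),
\]
\[
J=\frac{\xi'-\xi}{s+t+s'},\qquad m=\xi+sJ,\qquad m'=m+tJ,\qquad
T_0=\int t\,J\otimes J\int_0^1\delta_{m+\theta tJ}\,d\theta\,d\pi\ \ge0 .
\]
To estimate $T_0$, write
\[
\gamma_{s+t+s'}(\xi'-\xi)=\iint\gamma_s(x-\xi)\,\gamma_t(x'-x)\,\gamma_{s'}(\xi'-x')\,dx\,dx' .
\]
After normalization, the integrand is a Gaussian law for $(x,x')$ with mean $(m,m')$, under which $x$ has covariance at most $sI$. With probability at least $1/4$, both $|x-m|\le2\sqrt{ns}$ and $|x'-x|\ge t|J|$ hold. If also $[m,m']$ meets $B_1(x_0)$, then $1\le Ce^{s/4}e^{|x'-x|/2}e^{-|x-x_0|/2}$. So \eqref{mom} and Step 1 give
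\begin{equation}\label{loc}
\int_{\{[m,m']\cap B_1(x_0)\ne\emptyset\}}\big(|J|+t|J|^2\big)\,d\pi\le C\int e^{-|x-x_0|/2}u(x)\,dx\le Ce^{-d(x_0)/4}.
\end{equation}
Here we used that $\iint t^{-1}(|x|+|x|^2)e^{|x|/2}\gamma_t(x)\,dx\,\lambda(dt)$ is finite.

Let $X$ be a test vector field, and put $(\xi_0,s_0)=(\xi',s'+t)$. Since $\mathcal F\nu=\nu$, expanding $\mu(d\xi,ds)$ gives
\[
\int J\cdot X(m)\,d\pi=\int\frac{\xi_0-m}{s_0}\cdot X(m)\,Z_{p+1}\,d\nu^{\otimes(p+1)},\qquad\text{where}\quad\sum_{i=0}^p\frac{\xi_i-m}{s_i}=0 .
\]
The integral converges absolutely by \eqref{loc}. It vanishes by symmetry in the indices $0,\dots,p$. Exchanging $(\xi,s)$ and $(\xi',s')$ shows that $\int J\cdot X(m')\,d\pi=0$ as well. Therefore
\[
\int DX:dT_0=\int J\cdot\big(X(m')-X(m)\big)\,d\pi=0 .
\]
Let $T$ be the convolution of $T_0$ with a nonnegative mollifier supported in $B_1$. Then $T\ge0$, $\dv T=0$, and $\tr T\le Ce^{-d/4}$ by \eqref{loc}.

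\emph{Step 4. Conclusion.} If $T(e,e)\equiv0$, then $(\xi-\xi')\cdot e=0$ for $\mu\otimes\mu$-almost every pair. So $\mu$, and with it $\nu$, is carried by one hyperplane $\xi\cdot e=a$. The formula $u=\int\gamma_s(x-\xi)\,d\nu$ then gives the stated symmetry and monotonicity. Likewise, if $T\equiv0$, then $\nu$ is carried by a single centre, and $u$ is radial and tends to zero.

The monotonicity formula is Lemma \ref{stress}(i). Since $\nabla u$ is bounded, $e^{-d(x)/4}\le C\int e^{-|x-x'|/4}u^2(x')\,dx'$. Hence $\int_{B_R}\tr T\le C\int_{B_{2R}}u^2+o(1)$, and the hypothesis of (i) forces $T\equiv0$. Under the hypothesis of (ii), Lemma \ref{stress}(ii) applies for every $b$, with $e$ the inner normal of the half-space. Thus $T(e,e)\equiv0$. \qed

\end{document}
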